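\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\err}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dv}{div}

\title[Concentration of entropy dissipation for $2\times2$ systems]{Concentration of entropy dissipation for large solutions to $2\times2$ systems without genuine nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
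We study bounded solutions with finite entropy production to hyperbolic systems of two conservation laws in one space dimension. We prove that the entropy dissipation measures are concentrated on countably many Lipschitz curves, where they are given by the Rankine--Hugoniot formula. No nonlinearity is required of the characteristic fields, and the amplitude of the solution is arbitrary. We assume only that the two families have separated speeds and separated eigendirections. The result applies to one-dimensional elastodynamics with any smooth stress of positive slope, and to isentropic gas dynamics with any smooth pressure of positive slope, away from vacuum.
\end{abstract}
\maketitle

\section{Introduction}
Consider a system of two conservation laws
\begin{equation}\label{eq:sys}
\partial_tU+\partial_xF(U)=0\qquad\text{in an open set }\Omega\subset\R^2,
\end{equation}
and, for an entropy pair $(\eta,q)$, the entropy production
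$$\mu_\eta=\partial_t\eta(U)+\partial_xq(U).$$
If $U$ has bounded variation, the chain rule shows that $\mu_\eta$ is carried by the shock curves of $U$. The large solutions obtained by compensated compactness \cite{DiP,Ser} are only known to be bounded. It is a basic question whether they too dissipate entropy only along curves.

For scalar equations in one space dimension the answer is positive. De Lellis and Rivi\`ere \cite{DR} treated fluxes with isolated inflection points, and Bianchini and Marconi \cite{BM} treated all smooth fluxes. Marconi \cite{Mar} dropped the sign condition on $\mu_\eta$ for Burgers' equation. Ancona, Marconi and Talamini \cite{AMT26} extended this to quasi-entropy solutions with a weakly genuinely nonlinear flux. See \cite{DOW} for the structure of solutions in several dimensions, and \cite{TWW} for the related eikonal equation.

Less is known for systems. When both fields are genuinely nonlinear, solutions have vanishing mean oscillation outside a set of dimension at most one \cite{AMT25} and strong traces on Lipschitz curves \cite{Tal}; see also \cite{Gol}. The only concentration theorem for a coupled system that we found in the literature is in \cite{AMT26}. It concerns isentropic gas dynamics with $\gamma=3$ away from vacuum, whose Riemann invariants solve Burgers' equation with a source. All these results on systems rest on the regularizing effect of genuine nonlinearity. That effect is not available for a nonlinear wave equation whose stress has inflection points, where undamped periodic solutions can exist \cite{GR}, or is affine on some intervals.

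\subsection{Results and plan of the paper}
We assume that $F$ is smooth and that there are Riemann coordinates: $U=U(w,z)$ is a smooth diffeomorphism defined near a rectangle $R=[w_-,w_+]\times[z_-,z_+]$, and
$$\partial_wF=\lambda_1\partial_wU,\qquad\partial_zF=\lambda_2\partial_zU.$$
We identify states with points of $R$. An entropy pair is a map $(\eta,q)\in C^2(R;\R^2)$ with $q_w=\lambda_1\eta_w$ and $q_z=\lambda_2\eta_z$. Our only structural hypothesis is
\begin{equation}\label{eq:H}\tag{H}
\max_R\lambda_1<\min_R\lambda_2,\qquad
\det\big(\partial_wU(V),\partial_zU(V')\big)\neq0\quad\text{for all }V,V'\in R.
\end{equation}
It holds for every strictly hyperbolic system near any state, and for the $p$-system on every rectangle.

\begin{defi}\label{def:fes}
A weak solution $U:\Omega\to R$ of \eqref{eq:sys} is a \emph{finite entropy solution} if there is a locally finite measure $\nu\ge0$ such that $|\mu_\eta|\le\|(\eta,q)\|_{C^2}\,\nu$ for every entropy pair.
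\end{defi}

Note that one measure controls all entropies. If there is a uniformly convex entropy $E$, every solution that dissipates all convex entropies is of this kind, with $\nu=-C\mu_E$. Indeed, $C\|\eta\|_{C^2}E\pm\eta$ is convex. No sign is imposed in Definition \ref{def:fes}, so nonclassical shocks are allowed.

\begin{thm}\label{thm:main}
Assume \eqref{eq:H} and let $U$ be a finite entropy solution. There are a countable union $J$ of Lipschitz curves, with unit normal $n$, and measurable states $U^\pm:J\to R$ such that, for every entropy pair,
\begin{equation}\label{eq:jump}
\mu_\eta=\big((\eta,q)(U^+)-(\eta,q)(U^-)\big)\cdot n\;\mathscr H^1\llcorner J .
\end{equation}
\end{thm}

The states $U^\pm$ represent the normal traces of all entropy pairs, and they satisfy the Rankine--Hugoniot conditions. They need not be strong traces, since the system may be linear. The theorem covers the systems
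\begin{gather}
\partial_tv-\partial_xu=0,\qquad\partial_tu-\partial_x\sigma(v)=0,\label{eq:elasto}\\
\partial_t\rho+\partial_x(\rho u)=0,\qquad\partial_t(\rho u)+\partial_x\big(\rho u^2+P(\rho)\big)=0.\label{eq:gas}
\end{gather}

\begin{coro}\label{cor:app}
Let $\sigma$ and $P$ be smooth, with $\sigma'>0$ and $P'>0$. Consider a weak solution of \eqref{eq:elasto} or \eqref{eq:gas} with values in a compact convex set $\mathcal K$ of states, contained in $\{\rho>0\}$ in the second case. If it dissipates every entropy that is convex on $\mathcal K$, then all its entropy productions are concentrated on countably many Lipschitz curves.
\end{coro}

For $P=\rho^3/3$ this is the concentration theorem of \cite{AMT26}. We do not treat vacuum, nor large solutions of systems that violate \eqref{eq:H}.

In Section \ref{sec:ent} we recall the entropies supported in a half plane of states \cite{Ser,PT}, and make them positive by exponential weights, as in Lax \cite{Lax}.

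In Section \ref{sec:lag} we decompose the corresponding vector fields into curves. The use of Smirnov's theorem follows \cite{AMT26}. The idea that two families of curves which cannot cross must meet on a rectifiable set is Marconi's \cite{Mar}. The description of curves as level sets comes from \cite{ABC}; see also \cite{Tal}.

In Section \ref{sec:diffuse} we show that diffuse production can occur only where curves with small $w$ are absorbed and curves with large $w$ are emitted, or conversely, or where the same happens for $z$. For a scalar equation this contradicts conservation at once. For a large solution of a system it does not, because the entropies that make up the conserved quantities have a sign only on a single line $z=\zeta$ of states.

Section \ref{sec:stair} contains the main new argument. We build a staircase of curves on which the entropy flux can be evaluated on that line, up to negligible errors, and we compute the production from this flux. No compactness or regularity of $U$ is used. Section \ref{sec:app} proves Corollary \ref{cor:app}.

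\section{Entropies and Entropy Production}\label{sec:ent}

\subsection{Normalization}
Choose $s$ with $\max\lambda_1<s<\min\lambda_2$. Make a linear change of the independent variables that sends the directions $(1,s)$ and $(0,1)$ to the diagonals. We keep the names $(t,x)$, and draw $t$ upward and $x$ to the right. The characteristic directions become
$$e_1=(1,\ell_1),\qquad e_2=(\ell_2,1),\qquad|\ell_1|,|\ell_2|<\theta<1,$$
for a constant $\theta$. An entropy pair becomes a map $A=(A^t,A^x)\in C^2(R;\R^2)$ with $\partial_wA\parallel e_1$ and $\partial_zA\parallel e_2$. We call $A$ an \emph{entropy}, and we also write $A$ for the vector field $A(U)$. Its production is $\dv A$. The system gives two entropies $A^1,A^2$ with
\begin{equation}\label{eq:cons}
\dv A^j=0,\qquad\partial_wA^j=r_1^je_1,\qquad\partial_zA^j=r_2^je_2,\qquad\det\big(r_1(V),r_2(V')\big)\ne0 .
\end{equation}
This setting is invariant under a change of sign of any of $t,x,w,z$, and under the simultaneous exchange $t\leftrightarrow x$, $w\leftrightarrow z$.

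A vector field $B$ is \emph{vertical} if $|B^x|\le\theta B^t$, and \emph{horizontal} if $|B^t|\le\theta B^x$. A \emph{vertical curve} is a $\theta$-Lipschitz graph $x=\gamma(t)$. A \emph{path} is a $\theta$-Lipschitz graph $t=\gamma(x)$. A path meets a vertical curve at most once.

\subsection{Entropies supported in a half plane}
The functions $\alpha=A\wedge e_1$ and $\beta=A\wedge e_2$ determine $A$. The entropy equations read $\partial_w\alpha=A\wedge\partial_we_1$ and $\partial_z\beta=A\wedge\partial_ze_2$. This is a linear Goursat system. It has a unique solution when $\alpha$ is given on a line $w=\mathrm{const}$ and $\beta$ on a line $z=\mathrm{const}$.

Let $\chi_\xi$ be the solution with $\alpha=0$ on $\{w=\xi\}$ and $\beta=1$ on $\{z=z_-\}$. It is smooth in $(\xi,w,z)$, and $\chi_\xi(\xi,z)=\Theta(\xi,z)e_1$ with $\Theta>0$. For $\phi\in C^1$ and any $w_0$, the map $\int_{w_0}^w\phi(\xi)\chi_\xi(w,z)\dif\xi$ is therefore an entropy. Put
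$$\Pi^+[\phi]=\int_{w_-}^w\phi(\xi)\chi_\xi\dif\xi,\qquad\Pi^-[\phi]=\int_w^{w_+}\phi(\xi)\chi_\xi\dif\xi,$$
$$\E_1^+(\xi)=\{\Pi^+[\phi]:\phi\in C^1,\ \phi=0\text{ on }[w_-,\xi]\},$$
$$\E_1^-(\xi)=\{\Pi^-[\phi]:\phi\in C^1,\ \phi=0\text{ on }[\xi,w_+]\}.$$
The elements of these spaces vanish on $\{w\le\xi\}$ and on $\{w\ge\xi\}$, respectively. The objects $\tilde\chi_\zeta$ and $\E_2^\pm(\zeta)$ of the second family are defined symmetrically.

Fix a base state $(w_0,z_0)$ and $g\in C^1$. There is a unique entropy $A_g=\int_{w_0}^w\phi\chi_\xi\dif\xi$ with $\partial_wA_g=ge_1$ on $\{z=z_0\}$. Its density $\phi\in C^1$ solves the Volterra equation
\begin{equation}\label{eq:volt}
g(w)=\Theta(w,z_0)\phi(w)+\int_{w_0}^w\partial_w\chi^t_\xi(w,z_0)\phi(\xi)\dif\xi .
\end{equation}
Define $\tilde A_h$ symmetrically. By uniqueness for the Goursat problem, every entropy decomposes as
\begin{equation}\label{eq:dec}
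A=A(w_0,z_0)+A_g+\tilde A_h,\qquad ge_1=\partial_wA(\cdot,z_0),\quad he_2=\partial_zA(w_0,\cdot).
\end{equation}

\begin{lemma}\label{lem:cone}
There is $k>0$ with the following property. If $\phi\ge0$ is bounded and $e^{-k\xi}\phi$ is nondecreasing, then $\Pi^+[\phi]$ is vertical, and it is nonzero where $\int_{w_-}^w\phi>0$. The symmetric statement holds for $\Pi^-[\phi]$ if $e^{k\xi}\phi$ is nonincreasing.
\end{lemma}
\begin{proof}
There are $s_0,c_0,C_0>0$ such that $\theta\chi^t_\xi-|\chi^x_\xi|$ is at least $c_0$ for $|w-\xi|\le s_0$, and at least $-C_0$ everywhere. If $w-s_0>w_-$, monotonicity gives $\int_{w_-}^{w-s_0}\phi\le(ks_0)^{-1}\int_{w-s_0}^w\phi$. Take $k=2C_0/(c_0s_0)$.
\end{proof}

Let $\C_1^\pm(\xi)$ be the cone of the elements of $\E_1^\pm(\xi)$ whose density satisfies the hypothesis of the lemma. Splitting $(e^{\mp k\xi}\phi)'$ into positive and negative parts shows that each element of $\E_1^\pm(\xi)$ is a difference of two elements of $\C_1^\pm(\xi)$. The cones $\C_2^\pm(\zeta)$ consist of horizontal fields.

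\subsection{The production at a point}
The space of entropies is separable. By the Radon--Nikodym theorem there are linear functionals $L_p$ on it, of norm at most one, such that
$$\dv A=L_p(A)\,\nu(\mathrm dp).$$
They vanish on constants and on $A^1,A^2$. Fix a countable union $J$ of Lipschitz curves such that $\nu(\Gamma\setminus J)=0$ for every Lipschitz curve $\Gamma$. Our main task is to prove that $L_p=0$ for $\nu$-a.e.\ $p\notin J$.

\section{Lagrangian Representation}\label{sec:lag}

We recall two facts on a bounded field $Y$ whose divergence is a measure \cite{CF,Sil}. First,
\begin{equation}\label{eq:H1}
|\dv Y|\le C\|Y\|_\infty\mathscr H^1 .
\end{equation}
Second, $Y$ has normal traces $\Phi^\pm(Y)\in L^\infty$ on each Lipschitz graph. On a graph $t=\gamma(x)$ we use the normal $n=(1,-\gamma')$. Then $\Phi^\pm(Y)$ is the weak$^*$ limit, as $s\downarrow0$, of the averages of $n\cdot Y$ over the translates $\gamma\pm s'$, $0<s'<s$. The divergence theorem holds with these traces, and the restriction of $\dv Y$ to $\gamma$ is $(\Phi^+-\Phi^-)\dif x$.

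\subsection{Fields with disjoint supports}
In this subsection $(t,x)$ are any linear coordinates. Let $B$ be a bounded field with measure divergence and $|B^x|\le\Lambda B^t$. Our arguments are local, so we may multiply $B$ by a cutoff. Then $B$ is a normal $1$-current, and it is acyclic because $B^t>0$ wherever $B\neq0$. Smirnov's theorem \cite[Theorem C]{Smi} (see also \cite{PS}) gives a finite measure $\omega$ on $\Lambda$-Lipschitz graphs $x=\gamma(t)$, defined on compact intervals of positive length, such that
$$\int B\cdot\psi\dif t\dif x=\int\!\!\int(1,\gamma'(t))\cdot\psi(t,\gamma(t))\dif t\dif\omega(\gamma)$$
for all test fields $\psi$. There is no cancellation: the starting points are distributed as $(\dv B)^+$, the end points as $(\dv B)^-$, and almost every curve is tangent to $B$. For almost every $\gamma$ and almost every $t$, the point $(t,\gamma(t))$ is a Lebesgue point of $B$ at which $B\ne0$. We discard the other curves and call the remaining ones the \emph{curves of $B$}. A bounded field that vanishes on $\{B\ne0\}$ has zero traces on every curve of $B$.

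\begin{lemma}\label{lem:two}
Let $B,B'$ be as above, with $|B||B'|=0$ almost everywhere.
\begin{enumerate}
\item A given curve of $B'$ is disjoint from almost every curve of $B$ whose time interval overlaps its own in positive length.
\item The measures $(\dv B)^+\wedge(\dv B')^+$ and $(\dv B)^-\wedge(\dv B')^-$ are concentrated on countably many Lipschitz curves.
\item On either side of a Lipschitz graph $x=\Gamma(t)$, the product of the traces of $B$ and $B'$ vanishes almost everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The integral of $B^t$ over the $s$-neighbourhood of the given curve is $o(s)$, by the Lebesgue point property. A curve that meets it spends a time at least $cs$ in that neighbourhood when $s$ is small. Apply Fatou's lemma.

(2) We treat end points. By disintegration, couple the curves of the two fields into pairs $(\gamma_p,\gamma'_p)$ with a common end point $p$. The two curves of a pair cannot agree on an interval. So the pairs split into countably many classes, in each of which a fixed rational point separates the two curves, say $\gamma_p(\bar t)<\bar x<\gamma'_p(\bar t)$. Draw two independent pairs from one class, with end points $p,q$ and $t_p\le t_q$. By (1), almost surely
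$$\gamma_q(t_p)<x_p<\gamma'_q(t_p),\qquad\text{so that}\qquad|x_p-x_q|\le\Lambda(t_q-t_p).$$
Thus the end points of the class lie on a Lipschitz graph.

(3) Multiply both fields by the indicator function of $\{x<\Gamma(t)\}$. If the claim fails, a set of positive length in $\Gamma$ consists of starting or end points for both fields. Take independent points $p,q$ of this set with $t_p<t_q$.

If the curves of both fields end there, pass to a class as in (2). Then $\gamma_p$ is to the left of $\gamma'_q$ at time $\bar t$, and it reaches $\Gamma$ at time $t_p$. So the two curves meet, contrary to (1). The case of two starting points is symmetric. If a curve of one field starts at $p$ and a curve of the other ends at $q$, they meet as soon as $t_q-t_p$ is smaller than both lifetimes. This again contradicts (1).
\end{proof}

We return to the coordinates of Section \ref{sec:ent}.

\begin{coro}\label{cor:trace}
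On a Lipschitz graph over $t+x$ or over $t-x$, in particular on a path or a vertical curve, there are measurable states $U^\pm$ such that $\Phi^\pm(A)=n\cdot A(U^\pm)$ almost everywhere, for all entropies $A$.
\end{coro}
\begin{proof}
At almost every point, the trace $\Phi$ from one side is a linear functional on entropies. It is bounded in the uniform norm and equals $n\cdot A$ on constants. Apply Lemma \ref{lem:two}(3) with $t\pm x$ as the first coordinate, changing the sign of the horizontal fields if necessary. For each rational $\xi$ it shows that $\Phi$ vanishes on $\E_1^+(\xi)$ or on $\E_1^-(\xi)$. Hence there is $w_0$ such that $\Phi$ vanishes on $\E_1^+(\xi)$ for $\xi>w_0$ and on $\E_1^-(\xi)$ for $\xi<w_0$. There is a similar $z_0$. By uniform approximation, $\Phi$ vanishes on the last two terms of \eqref{eq:dec}.
\end{proof}

\subsection{Low paths}
\begin{defi}
A path is \emph{$\zeta$-low} if $\Phi^+(Y)\Phi^-(Y)\le0$ almost everywhere on it, for every bounded field $Y$ that has measure divergence and vanishes on $\{z\le\zeta\}$.
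\end{defi}

The curves of a field in $\C_2^-(\zeta)$ are $\zeta$-low. A $\zeta$-low path is $\zeta'$-low for all $\zeta'\ge\zeta$, and every path is $z_+$-low.

\begin{lemma}\label{lem:low}
The $\zeta$-low paths are stable under restriction, concatenation, uniform limits, maxima and minima. If $\gamma$ is $\zeta$-low, then:
\begin{enumerate}
\item $|\Phi^\pm(D)|\dif x\le\|D\|_{C^2}\,\nu\llcorner\gamma$ for all $D\in\E_2^+(\zeta)$;
\item almost no curve of a field $D\in\C_2^+(\zeta)$ passes from one side of $\gamma$ to the other.
\end{enumerate}
\end{lemma}
\begin{proof}
The definition is local, so restrictions and concatenations are allowed. It is equivalent to
\begin{equation}\label{eq:low}
\dv(Y1_{t<\gamma})=\vartheta\dv Y\quad\text{for some $\vartheta$ with}\quad1_{t<\gamma}\le\vartheta\le1_{t\le\gamma}.
\end{equation}
This passes to uniform limits, by weak$^*$ compactness of $\vartheta$ in $L^\infty(|\dv Y|)$. The maximum and the minimum of two paths are limits of finite concatenations. Claim (1) follows from $|\Phi^\pm|\le|\Phi^+-\Phi^-|$.

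For (2), fix rationals $x_1<x_2$ interior to the domain of $\gamma$. Let $Y$ be the superposition of the curves of $D$ that are below $\gamma$ at $x_1$ and above it at $x_2$, or conversely. It is divergence free for $x_1<x<x_2$. By \eqref{eq:low}, so is $Y1_{t<\gamma}$. The mass of these curves below $\gamma$ is therefore the same at $x_1$ and at $x_2$, so it is zero.
\end{proof}

\subsection{Ordered arcs}
\begin{lemma}\label{lem:arcs}
Let $W^-\in\C_1^-(\xi)$ and $W^+\in\C_1^+(\xi)$. Suppose that $-L_p(W^-)$ and $L_p(W^+)$ are bounded below by a positive constant on a set of positive measure. That set contains a compact set $K$ of positive measure for which the following holds.

Let $\{t_0<t<t_1\}$ be a sufficiently thin slab, and let $M>0$ be the measure of the part of $K$ in it. There is a Lipschitz function $\pi$ from the slab onto $[0,M]$, nondecreasing in $x$, such that:
\begin{enumerate}
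\item for almost every $y$, the level set $\{\pi=y\}$ is a vertical curve $\Gamma_y$ crossing the slab, and $y'\mapsto\Gamma_{y'}$ is continuous at $y$;
\item there is a point $p(y)\in\Gamma_y\cap K$ such that $\Gamma_y$ follows a curve of $W^-$ below $p(y)$ and a curve of $W^+$ above it;
\item $y\mapsto p(y)$ carries the Lebesgue measure to the restriction of $\nu$ to the part of $K$ in the slab.
\end{enumerate}
If almost all points of the boundary lines are Lebesgue points of $U$, then $\partial_xπ=0$ almost everywhere on $\{t=t_0,\ W^-=0\}$ and on $\{t=t_1,\ W^+=0\}$.
\end{lemma}
\begin{proof}
Choose $K$ and $\tau>0$ so that the end points of the curves of $W^-$ with lifetime at least $\tau$ have a distribution larger than a positive multiple of $\nu\llcorner K$. Ask the same of the starting points of the curves of $W^+$. Let $t_1-t_0<\tau$. Reweight these curves by bounded factors, so that both distributions equal $\nu$ on the part of $K$ in the slab and vanish elsewhere. Join the curves at their common points by disintegration, and cut them at $t_0$ and $t_1$.

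The superposition $Y$ of the joined curves is bounded, vertical and divergence free. Put $\pi=\int_{-\infty}^xY^t$, so that $\nabla\pi\cdot Y=0$. Since $W^-$ and $W^+$ have disjoint supports, almost every joined curve is tangent to $Y$. Thus $\pi$ is constant on it, and its value is uniformly distributed on $[0,M]$.

We have $|\partial_t\pi|\le\theta\partial_x\pi$. So a level set either has interior points, which happens for countably many values, or is a single vertical curve at which the level sets are continuous. On that curve $p(y)$ is determined as the point where $w$ passes from below $\xi$ to above $\xi$. Finally, $\partial_x\pi(t_0,\cdot)$ is the density of the curves at time $t_0$, and it is bounded by a multiple of the trace of $W^-$. The same holds at $t_1$.
\end{proof}

We call $y$ the \emph{label} of $p(y)$. We also write $\Gamma_p$ for the arc through a point $p$.

\section{Structure of the Diffuse Part}\label{sec:diffuse}

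\begin{lemma}\label{lem:L}
For $\nu$-a.e.\ $p\notin J$ the following statements hold, together with their analogues for the second family.
\begin{enumerate}
\item $L_p(B)L_p(B')\le0$ for all rational $\xi$, $B\in\C_1^+(\xi)$ and $B'\in\C_1^-(\xi)$.
\item $\big|L_p\big(\int_{w_0}^w\phi\chi_\xi\dif\xi\big)\big|\le C\|\phi\|_{W^{1,1}}$ for all $w_0$ and all $\phi\in C^1$.
\item For each finite set of entropies and each $s>0$, the points $p'\notin J$ at which $|L_{p'}-L_p|<s$ on that set have positive $\nu$-measure.
\end{enumerate}
\end{lemma}
\begin{proof}
Claim (1) follows from Lemma \ref{lem:two}(2) and separability. For (3), evaluate $L_p$ on a dense sequence of entropies, and take $p$ whose image in $\R^{\mathbb N}$ lies in the support of the image of $\nu\llcorner J^c$.

For (2), consider the Lipschitz vertical fields
$$N_\xi^+=\Pi^+\big[e^{k(\cdot-\xi)}1_{(\xi,w_+]}\big],\qquad N_\xi^-=\Pi^-\big[e^{k(\xi-\cdot)}1_{[w_-,\xi)}\big].$$
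For continuous $h$, the entropy $\int h(\xi)N^\pm_\xi\dif\xi$ has $C^2$ norm at most $C\|h\|_\infty$. So $L_p$ acts on it as a measure in $\xi$ of mass at most $C$. If $N_\xi^{\pm,s}$ is a mollification in $\xi$, it follows that
$$\int|\dv N^{\pm,s}_\xi|(O)\dif\xi\le C\nu(O)\qquad\text{for }O\Subset\Omega .$$
By Fatou's lemma, $m_\xi^\pm=\dv N_\xi^\pm$ is a measure for almost every $\xi$, with the same integral bound. Since $N^{\pm,s}_\xi\to N^\pm_\xi$ uniformly, \eqref{eq:H1} gives $|m^\pm_\xi|(\Gamma\setminus J)=0$ for every Lipschitz curve $\Gamma$. By Lemma \ref{lem:two}(2), $m_\xi^+$ and $m_\xi^-$ therefore have opposite signs outside $J$.

The difference $N_\xi^+-N_\xi^-=\int_\xi^we^{k|\xi'-\xi|}\chi_{\xi'}\dif\xi'$ is a uniform limit of entropies that are bounded in $C^2$. Hence
$$|m_\xi^+|\le|m_\xi^+-m_\xi^-|\le C\nu\qquad\text{outside }J.$$
Now $\Pi^+[\phi]=\phi(w_-)N^+_{w_-}+\int(\phi'-k\phi)N_\xi^+\dif\xi$, which proves (2) for $w_0=w_-$. Changing $w_0$ adds an entropy of $C^2$ norm at most $C\|\phi\|_{L^1}$.
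\end{proof}

From now on we fix a point as in the lemma and write $L$ for its functional. Put
\begin{align*}
a&=\max\{\xi:L=0\text{ on }\E_1^-(\xi)\},&b&=\min\{\xi:L=0\text{ on }\E_1^+(\xi)\},\\
c&=\max\{\zeta:L=0\text{ on }\E_2^-(\zeta)\},&d&=\min\{\zeta:L=0\text{ on }\E_2^+(\zeta)\}.
\end{align*}
The extrema are attained, as one sees by translating densities.

Suppose that $a\ge b$, and take a base state with $w_0\in[b,a]$. A density with $\phi(w_0)=0$ is a $W^{1,1}$ limit of densities that vanish near $w_0$. By Lemma \ref{lem:L}(2) and \eqref{eq:volt},
\begin{equation}\label{eq:noflip}
L(A_g)=k_1\,g(w_0)\qquad\text{for a constant }k_1 .
\end{equation}

If $a<b$ we say that the first family \emph{flips}. For $\xi\in(a,b)$, the functional $L$ is then nonzero on both cones $\C_1^\pm(\xi)$, and the cones are nested in $\xi$. By Lemma \ref{lem:L}(1), after replacing $w$ by $-w$ if necessary,
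\begin{equation}\label{eq:sign}
L\ge0\ \text{ on }\C_1^+(\xi),\qquad L\le0\ \text{ on }\C_1^-(\xi),\qquad a<\xi<b .
\end{equation}
We normalize the second family in the same way if $c<d$.

An entropy is \emph{increasing at level $\zeta$} if $\partial_wA(\cdot,\zeta)=ge_1$ with $g\ge0$. Consider the properties
\begin{itemize}
\item[$(\mathrm I_\zeta^+)$] $L(A)\ge0$ for all $\xi>a$ and all $A\in\E_1^+(\xi)$ that are increasing at level $\zeta$;
\item[$(\mathrm I_\zeta^-)$] $L(A)\ge0$ for all $\xi<b$ and all $A\in\E_1^-(\xi)$ that are increasing at level $\zeta$.
\end{itemize}
The reflection $(t,w)\mapsto(-t,-w)$ preserves \eqref{eq:sign} and exchanges these two properties. They do not follow from \eqref{eq:sign}, because an entropy that is increasing at one level need not be vertical at the others.

\begin{prop}\label{prop:key}
Let $a<b$. If $c<d$, then $(\mathrm I_c^+)$ holds. If $c\ge d$, then $(\mathrm I_\zeta^+)$ or $(\mathrm I_\zeta^-)$ holds for some $\zeta\in[d,c]$.
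\end{prop}

We prove this in Section \ref{sec:stair}.

\begin{lemma}\label{lem:meas}
Let $a<b$. Assume $(\mathrm I_\zeta^+)$ and take the base state $(a,\zeta)$, or assume $(\mathrm I_\zeta^-)$ and take the base state $(b,\zeta)$. Then $g\mapsto L(A_g)$ is a nonzero nonnegative measure.
\end{lemma}
\begin{proof}
We treat the first case. The functional is nonzero because $b>a$. Let $g\ge0$. Let $\vartheta_s(\xi)=\vartheta((\xi-a)/s)$, where $\vartheta$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. By assumption, $L(A_{g(1-\vartheta_s)})\ge0$. Put
$$\psi_s(\xi)=\frac{g(a)}{\Theta(a,\zeta)}\,e^{-k(\xi-a)}\vartheta_s(\xi).$$
By \eqref{eq:volt}, the density of $A_{g\vartheta_s}$ differs from $\psi_s$ by a function that vanishes at $a$ and is $O(s)$ in $W^{1,1}(a,w_+)$. Since $L=0$ on $\E_1^-(a)$, Lemma \ref{lem:L}(2) shows that this difference contributes $O(s)$ to $L$. Moreover, $\int_a^w\psi_s\chi_\xi\dif\xi=-\Pi^-[\psi_s]+O(s)$ in $C^2$, and $\Pi^-[\psi_s]\in\C_1^-(a+2s)$. By \eqref{eq:sign}, $L(A_{g\vartheta_s})\ge-Cs$. Let $s\downarrow0$.
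\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We choose a base state $(w_0,z_0)$ so that
$$T_1(g)=L(A_g),\qquad T_2(h)=L(\tilde A_h)$$
are both measures of constant sign. If neither family flips, take $(w_0,z_0)\in[b,a]\times[d,c]$ and use \eqref{eq:noflip}. If both flip, take $(a,c)$, and apply Proposition \ref{prop:key} and Lemma \ref{lem:meas} to each family. If only one flips, say the first, take the base state given by these two results. Then $z_0\in[d,c]$, and \eqref{eq:noflip} applies to the second family.

Apply $L$ to the decompositions \eqref{eq:dec} of $A^1$ and $A^2$. This gives
$$\int r_1(w,z_0)\dif T_1(w)+\int r_2(w_0,z)\dif T_2(z)=0 .$$
The determinant in \eqref{eq:cons} has constant sign. So neither integral can vanish unless its measure does, and the two integrals are linearly independent if both measures are nonzero. Hence $T_1=T_2=0$, and $L=0$ by \eqref{eq:dec}.

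Thus every $\dv A$ is concentrated on $J$. Up to an $\mathscr H^1$-null set, $J$ is covered by countably many $C^1$ graphs over $t+x$ or $t-x$. Formula \eqref{eq:jump} follows from \eqref{eq:H1} and Corollary \ref{cor:trace}.
\end{proof}

\section{Construction of the Staircase}\label{sec:stair}

We prove Proposition \ref{prop:key} by contradiction, in five steps. We use two small parameters, first $\eps$ and then $\kappa$. Constants $C$ depend on neither, and constants $C_\eps$ do not depend on $\kappa$.

\step{1. A lower bound for the flux across a low path.}
Suppose that the proposition fails, and let $\mathcal I=[\min\{c,d\},c]$. This interval is compact, and $A_g$ depends continuously on the level at which $g$ is prescribed. So there are $\delta>0$ and $a<\xi_1<\xi_1'<b$ with the following property. For each $\zeta$ close to $\mathcal I$ there is $A_\zeta\in\E_1^+(\xi_1)$, increasing at level $\zeta$, with
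\begin{equation}\label{eq:viol}
\|A_\zeta\|_{C^2}\le1,\qquad L(A_\zeta)\le-\delta .
\end{equation}
If $c\ge d$, there is also $A'_\zeta\in\E_1^-(\xi_1')$ with the same properties.

Fix $\xi_0\in(a,\xi_1)$ and $\xi_0'\in(\xi_1',b)$. Choose $B\in\C_1^+(\xi_0)$ with $B^t\ge1$ on $\{w\ge\xi_1\}$, and symmetrically $B'\in\C_1^-(\xi_0')$. Choose $W^-\in\C_1^-(\xi_0)$ and $W^+\in\C_1^+(\xi_0')$ with $L(W^-)<0<L(W^+)$.

Next choose levels $\zeta_0<\dots<\zeta_{N+1}$ within $\eps$ of $\mathcal I$, with gaps at most $\eps$ and $\zeta_N\le c$, and two fields $D^\pm$, as follows.
\begin{itemize}
\item If $c<d$, take $N=0$ and $\zeta_0=c<\zeta_1<d$. Choose $D^\pm\in\C_2^\pm(\zeta_1)$ with $L(D^-)<0<L(D^+)$.
\item If $c\ge d$, take $\zeta_0<d$ and $\zeta_{N+1}>c$. Choose $D^+\in\C_2^+(\zeta_0)$ and $D^-\in\C_2^-(\zeta_{N+1})$ with $L(D^\pm)\ne0$. If $d=z_-$, take instead $\zeta_0=z_-$ and omit $D^+$. If $c=z_+$, take $\zeta_{N+1}=z_+$ and omit $D^-$.
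\end{itemize}

For each $j\le N$ there is a finite set $\F_j\subset\C_2^-(\zeta_j)$ such that, on every $\zeta_{j+1}$-low path $\gamma$,
\begin{equation}\label{eq:flux}
\Phi^-(A_{\zeta_j})\dif x\ \ge\ -C\eps\,\Phi^-(B)\dif x-C_\eps\Big(\nu\llcorner\gamma+\sum_{D\in\F_j}|\Phi^-(D)|\dif x\Big).
\end{equation}
To see this, write $A=A_{\zeta_j}$, and let $(\bar w,\bar z)$ be the lower trace state at a point of $\gamma$, given by Corollary \ref{cor:trace}. If $\bar w\le\xi_1$, then $\Phi^-(A)=0$ and $\Phi^-(B)\ge0$, so there is nothing to prove. Otherwise $\Phi^-(B)\ge1-\theta^2$. The decomposition \eqref{eq:dec} at the base state $(\bar w,\zeta_j)$ gives
$$\Phi^-(A)=n\cdot A(\bar w,\zeta_j)+\Phi^-(\tilde A_h).$$
The first term is nonnegative, because $A$ is increasing at level $\zeta_j$ and $n\cdot e_1>0$.

Cut off the density of $\tilde A_h$ on an interval of length $3\eps$ containing $[\zeta_j,\zeta_{j+1}]$. Up to a uniform error $C\eps$, this writes $\tilde A_h$ as the sum of an element of $\E_2^+(\zeta_{j+1})$ and an element of $\E_2^-(\zeta_j)$. The first has $C^2$ norm at most $C_\eps$, and Lemma \ref{lem:low}(1) controls its trace. As $\bar w$ varies, the second stays in a set that is precompact in the uniform norm. Up to another error $\eps$, it is therefore one of finitely many differences of elements of $\C_2^-(\zeta_j)$. These elements form $\F_j$, and \eqref{eq:flux} follows.

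If $c\ge d$, we enlarge $\F_j$ so that the reflected inequality holds for $A'_{\zeta_j}$ and $B'$. Note that $L=0$ on $\F_j$, since $\zeta_j\le c$.

\step{2. A strip in which the errors are small.}
By Lemma \ref{lem:L}(3) there is a set $K\subset\Omega\setminus J$ of positive measure on which $|L_p-L|\le\kappa^2$ for the finitely many entropies chosen above. Every Lipschitz curve meets $K$ in a $\nu$-null set. Shrinking $K$, we may assume the following.
\begin{itemize}
\item $K$ is compact, and Lemma \ref{lem:arcs} applies to $W^\pm$.
\item Almost every point of $K$ is a starting or end point, according to the sign of $L(D^\pm)$, of a curve of $D^\pm$ whose length is at least some fixed $\tau>0$.
\item If $c<d$, the transposed Lemma \ref{lem:arcs} applies to $D^\pm$ in a slab that contains a neighbourhood of $K$. It gives an ordered family of paths through the points of $K$, which we call \emph{$2$-arcs}. Each follows a curve of $D^-$ on the left of its point and a curve of $D^+$ on the right.
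\end{itemize}

Let $K_r$ be the open $2r$-neighbourhood of $K$, and take $r$ so small that $\nu(K_r\setminus K)\le\kappa^3\nu(K)$. Cut the plane into slabs of height $r$, along $\nu$-null lines almost all of whose points are Lebesgue points of $U$. In one slab $\Sigma=\{t_0<t<t_1\}$ we have
$$\nu(\Sigma\cap K_r\setminus K)\le\kappa^3M,\qquad M=\nu(\Sigma\cap K)>0 .$$
Apply Lemma \ref{lem:arcs} in $\Sigma$. By Lusin's theorem there is a compact set $\mathcal Y$ of labels, omitting measure at most $\kappa^3M$, on which $\Gamma_y$ and $p(y)$ are defined and continuous. Working in a bounded neighbourhood of $K$, define the error measure on labels by
$$\err=\mathscr L^1\llcorner([0,M]\setminus\mathcal Y)+\pi_\#\big(\nu\llcorner(\Sigma\setminus K)\big)+\pi_\#\big(\mathscr H^1\llcorner(\{t=t_0,\,w>\xi_0\}\cup\{t=t_1,\,w<\xi_0'\})\big).$$
The last term is singular, since $\partial_x\pi=0$ almost everywhere on those sets. Outside $K_r$ the function $\pi$ is locally constant, so that part of the second term is atomic. The absolutely continuous part of $\err$ thus has mass at most $2\kappa^3M$. By differentiation of measures, there are a label $y_*\in\mathcal Y$ and arbitrarily short intervals $I\ni y_*$, with end points in $\mathcal Y$, such that
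\begin{equation}\label{eq:err}
\err(I)\le\kappa^2|I| .
\end{equation}

Let $S$ be the closed strip between the two arcs labelled by the end points of $I$. We call these arcs its \emph{edges}. Put $K_S=p(\mathcal Y\cap I)$. If $I$ is short, then $S$ is thin and $K_S$ is close to $p(y_*)$. Paths that pass near $p(y_*)$ then stay away from the top and the bottom of $S$, and the curves of $D^\pm$ attached to $K_S$ reach an edge.

A point of $K_S$ is \emph{good} if $\err(I')\le\kappa|I'|$ for every closed interval $I'\subset I$ that contains its label. By \eqref{eq:err} and the maximal inequality, the set $K_g$ of good points satisfies $\nu(K_g)\ge|I|/2$.

The \emph{bad curves of level $j$} are the curves of the fields in $\F_j$ that pass near $p(y_*)$, restricted to $S$. They are $\zeta_j$-low. Let $m_j$ be the distribution of their starting and end points in the interior of $S$.

The curves of $D^+$ attached to $K_S$ all reach the same edge. By Lemma \ref{lem:two}(3), the points where they meet it, and the points where the bad curves of level $0$ meet it, have mutually singular distributions. So there is a relatively open subset $G$ of this edge that contains almost all of the former points and is met by bad curves of mass at most $\kappa^2|I|$. We add to $m_0$ the distribution of these meeting points in $G$. If $D^+$ was omitted, there are no bad curves of level $0$, and we let $G$ be a whole edge. Since $|L_p|\le\kappa^2$ on $\F_j$ for $p\in K$, \eqref{eq:err} gives
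\begin{equation}\label{eq:m}
\sum_jm_j(S)\le C_\eps\kappa^2|I| .
\end{equation}

\step{3. Staircases.}
Suppose that we are given an index $j$, a point $p_0\in K_S$, a set $K^*\subset K_g$ of positive measure to the right of $\Gamma_{p_0}$, and a path $\overline h$, or $\overline h=+\infty$. For $p\in K^*$, let $\mathcal P_p$ be the family of $\zeta_{j+1}$-low paths that
\begin{itemize}
\item start on $\Gamma_{p_0}$, at or below $p_0$;
\item end at $p$;
\item never go above $\overline h$.
\end{itemize}
Assume that each $\mathcal P_p$ is nonempty. By Lemma \ref{lem:low} it has a highest element $g_p$.

Almost every $p\in K^*$ lies strictly below $g_{p'}$ for some $p'\in K^*$ with a larger label. Indeed, let $p,p'$ be exceptional points, with $p'$ to the right of $\Gamma_p$. One can go from $p$ to $p'$ by moving down along $\Gamma_p$ and then to the right along $g_{p'}$. Hence $x-t$ increases by at least a fixed multiple of $|p'-p|$. So the exceptional points lie on a Lipschitz graph, which meets $K$ in a null set.

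By Lindel\"of's theorem, finitely many points $p_1,\dots,p_m\in K^*$, ordered by label, suffice to cover at least half of $K^*$ in this way. If $l<i$ and $g_{p_i}$ passes through or above $p_l$, then $g_{p_i}\ge g_{p_l}$. Otherwise we could switch paths at a crossing and raise $g_{p_i}$. In this case we discard $p_l$. For the remaining points, $g_{p_i}$ passes strictly below $p_l$ for $1\le l<i$, and switching shows that $g_{p_i}\le g_{p_l}$.

The $i$-th \emph{step} is the part of $g_{p_i}$ between $\Gamma_{p_{i-1}}$ and $\Gamma_{p_i}$. At least half of $K^*$ lies strictly below the steps.

Let $Z^*$ be the union of all paths in $\mathcal P_{p_1},\dots,\mathcal P_{p_m}$. This closed set contains the steps and has no point above them. A \emph{piece} is a subarc of a bad curve of level $j$ that lies to the right of $\Gamma_{p_0}$ and never goes above $\overline h$. If a piece meets $Z^*$ at two points, then it lies in $Z^*$ between them, by concatenation. So a piece consists of at most three parts: a middle arc in $Z^*$, and two \emph{outer arcs}, which touch the steps at most at their end points.

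Almost every piece meets the steps in a set of length zero. Restrict a superposition of pieces to the region above the steps, or to the region below them. The part of its divergence that lies on the steps then comes only from the end points of these three arcs. We obtain the following bounds.
\begin{itemize}
\item[(S1)] Both traces of the superposition on the steps have $L^1$ norm at most $C$ times the mass of the pieces.
\item[(S2)] The upper trace has $L^1$ norm at most $C$ times the mass of the outer arcs that reach or leave a step from above.
\end{itemize}

\step{4. Choice of a staircase that few bad curves cross.}
We show that the data of Step 3 can be chosen so that
\begin{equation}\label{eq:cost}
\sum_{D\in\F_j}\int_{\rm steps}\min\big\{|\Phi^+(D)|,|\Phi^-(D)|\big\}\dif x\le C_\eps\kappa^2\nu(K^*).
\end{equation}
When $c\ge d$ we allow the reflections $x\mapsto-x$ and $(t,w)\mapsto(-t,-w)$. The second one exchanges $A_\zeta,B$ with $A'_\zeta,B'$. Steps 1 and 2 are symmetric under both in this case.

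\step{4.1. The case $c\ge d$.}
For $1\le j\le N$, let $Z_j$ be the union of all $\zeta_j$-low paths in $S$ that join the two edges. Define $Z_0$ in the same way, using only the paths that do not meet $G$. These sets are closed. We call a component of $S\setminus Z_j$ a \emph{hole of level $j$}.

Given a point outside $Z_j$, let $\overline h$ be the lowest of these paths passing above it, and $\underline h$ the highest passing below it. We set $\overline h=+\infty$ or $\underline h=-\infty$ if there is none. The hole containing the point is a component of $\{\underline h<t<\overline h\}$.

By concatenation, a bad curve of level $j$ meets $Z_j$ in a connected set. Each of its at most two remaining arcs lies in one hole. Such an arc contains a starting or end point of the curve in the interior of $S$ or, if $j=0$, a point of $G$. Otherwise it would be part of one of the paths that define $Z_j$. Consequently,
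\begin{equation}\label{eq:hole}
\text{the arcs of bad curves in a hole $H$ of level $j$ have total mass at most }m_j(H).
\end{equation}

Almost no point of $K_g$ lies in $Z_0$. This is trivial if $D^+$ was omitted, since $Z_0$ is then empty. Otherwise, for each component of $G$, consider the lowest path defining $Z_0$ that ends above that component, and the highest that ends below it. There are countably many such paths. By Lemma \ref{lem:low}(2), almost no curve of $D^+$ crosses any of them. So almost every $p\in K_g$ lies strictly between the two paths associated with the component that its curve reaches. No point of $Z_0$ lies there.

Take $p\in K_g\setminus Z_0$. Let $j$ be the first index with $p\in Z_{j+1}$, or $j=N$ if there is none. Then $p$ lies in a hole of level $j$, and a $\zeta_{j+1}$-low path joins $p$ to an edge. In the first case this is the definition of $Z_{j+1}$. In the second we use the curve of $D^-$, or any path if $D^-$ was omitted.

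Holes of one level are disjoint. By \eqref{eq:m} we can therefore find an index $j$, a hole $H$ of level $j$ and a set $K_1\subset K_g\cap H$ of positive measure with
$$m_j(H)\le C_\eps\kappa^2\nu(K_1),$$
such that each point of $K_1$ is joined to the same edge by a $\zeta_{j+1}$-low path. After a reflection this is the left edge. Let $\underline h,\overline h$ be the paths that bound $H$. They are also $\zeta_{j+1}$-low. Taking maxima with $\underline h$ and minima with $\overline h$, we may assume that our paths stay between the two.

Choose $p_0\in K_1$ with at least half of $K_1$ to the right of $\Gamma_{p_0}$. For at least half of these points the path passes at or below $p_0$, or for at least half it passes at or above $p_0$. After the second reflection we may assume the former. These points form $K^*$, and $\nu(K^*)\ge\nu(K_1)/4$.

Build the staircase with these data. Since $p_0$ and $p_m$ belong to $H$, we have $\underline h<\overline h$ between $\Gamma_{p_0}$ and $\Gamma_{p_m}$, and the steps lie between $\underline h$ and $\overline h$. Thus at every point of a step, $H$ is adjacent to the step on at least one side. On that side a field $D\in\F_j$ is the superposition of its arcs in $H$, and these arcs are pieces. Now (S1) and \eqref{eq:hole} give \eqref{eq:cost}.

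\step{4.2. The case $c<d$.}
Here $j=0$, no reflection is allowed, and $G$ lies on the right edge. Say that $p'\in K_g$ \emph{dominates} $p\in K_g$ if
\begin{itemize}
\item $p$ is to the right of $\Gamma_{p'}$;
\item the $2$-arc of $p$ is below that of $p'$;
\item both $2$-arcs leave $S$ through the same component of $G$.
\end{itemize}
Almost every point is dominated. Indeed, two undominated points belonging to one component are ordered in the same way by their arcs and by their $2$-arcs. One goes from the first to the second by moving right along a $2$-arc and then up along an arc. So $t+x$ increases by a fixed multiple of their distance, and these points lie on a Lipschitz graph.

Choose finitely many points that together dominate at least half of $K_g$, and discard those dominated by another chosen point. Within each component of $G$, the remaining points are ordered in the same way by arcs and by $2$-arcs. Each covered point is therefore dominated by the chosen point whose $2$-arc is next above its own, and we assign it to that point.

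The \emph{trap} of a chosen point is the union of the parts of $S$ that lie strictly between its $2$-arc and the $2$-arc of a point assigned to it. The traps are disjoint, and they meet the right edge inside $G$. By \eqref{eq:m}, some chosen point $p_0$, with assigned set $K^*$, satisfies
$$m_0(\text{trap of }p_0)\le C_\eps\kappa^2\nu(K^*).$$
Let $\overline h$ be the $2$-arc of $p_0$. For $p\in K^*$, the left half of the $2$-arc of $p$ gives an element of $\mathcal P_p$. So we can build the staircase.

By Lemma \ref{lem:two}(1), almost no bad curve meets the right half of any of the $2$-arcs of $p_0,\dots,p_m$. Consider an outer arc that reaches the $i$-th step from above. It lies above $g_{p_i}$ and below $\overline h$. It cannot start on $\Gamma_{p_0}$, since it would then begin a path in $\mathcal P_{p_i}$. So it starts in the interior of $S$, at a point of the trap.

Now consider an outer arc that leaves the $i$-th step upward. It stays above $g_{p_i}$, then above the $2$-arc of $p_i$, and always below $\overline h$. So it ends in the trap, either in the interior of $S$ or on $G$.

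The outer arcs in (S2) thus have mass at most $m_0(\text{trap of }p_0)$. This bounds the upper traces where the steps are strictly below $\overline h$. Where they coincide with $\overline h$, the traces of the fields in $\F_0$ vanish almost everywhere, because $\overline h$ follows a curve of $D^+$. This proves \eqref{eq:cost}.

\step{5. Conclusion.}
Call a label $y\in\mathcal Y$ in the range of a step \emph{alive} if $p(y)$ is on or above that step. These labels form a closed set, which contains both end points of the range. Call \emph{runs} the closures of the complementary intervals, and keep only the runs that contain the label of a good point. Their total length $\ell$ is at least $\nu(K^*)/2$ by Step 3, and each of them satisfies $\err(I')\le\kappa|I'|$.

Fix a run $I'$. Consider the region bounded by the line $t=t_0$, the step, and the two arcs labelled by the end points of $I'$. These two labels are alive, so the lateral sides of the region follow curves of $W^-$. No field in $\E_1^+(\xi_0)$ has any flux through them. For $A=A_{\zeta_j}$ or $A=B$, the flux through the bottom is $O(\err(I'))$.

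The region contains $p(y)$ for every $y\in\mathcal Y$ interior to $I'$, and the rest of it has $\nu$-measure $O(\err(I'))$. Let $X$ be the union of the parts of the steps that lie over our runs. The divergence theorem, summed over the runs, gives
\begin{equation}\label{eq:balance}
\Big|\int_X\Phi^-(A)\dif x-L(A)\,\ell\Big|\le C\kappa\ell\qquad\text{for }A=A_{\zeta_j}\text{ and }A=B .
\end{equation}

Since $\nu(X\cap K)=0$, we also have $\nu(X)\le\kappa\ell$. The two traces of $D\in\F_j$ on $X$ differ by at most $C_\eps\nu(X)$ in $L^1$. So \eqref{eq:cost} gives
$$\sum_{D\in\F_j}\int_X|\Phi^-(D)|\dif x\le C_\eps\kappa\ell .$$
The steps are $\zeta_{j+1}$-low. Integrate \eqref{eq:flux} over $X$, use \eqref{eq:viol} and \eqref{eq:balance}, and divide by $\ell$. We obtain
$$-\delta\ge-C\eps-C_\eps\kappa .$$
This is false if we choose first $\eps$ and then $\kappa$ small enough. Proposition \ref{prop:key} is proved, and with it Theorem \ref{thm:main}.\qed

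\section{Applications to Elastodynamics and Gas Dynamics}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:app}]
In both cases the energy $E$ is uniformly convex on $\mathcal K$. Hence $|\mu_\eta|\le C\|\eta\|_{C^2}|\mu_E|$ for every $C^2$ entropy on $\mathcal K$. It suffices to prove that $\mu_E$ is concentrated on countably many Lipschitz curves.

Consider \eqref{eq:elasto}. Modify $\sigma$ away from the values of $v$ in $\mathcal K$, so that $\inf_\R\sigma'>0$. Then
$$w=u+\int_0^v\sqrt{\sigma'},\qquad z=u-\int_0^v\sqrt{\sigma'}$$
are global coordinates. The speeds are $\lambda_1=-\sqrt{\sigma'}$ and $\lambda_2=\sqrt{\sigma'}$, and the eigendirections are $(1,\sqrt{\sigma'})$ and $(1,-\sqrt{\sigma'})$. So \eqref{eq:H} holds on every rectangle. On a rectangle containing $\mathcal K$ the solution has finite entropy, and Theorem \ref{thm:main} applies.

For \eqref{eq:gas}, introduce locally the mass coordinate $y$, with $\mathrm dy=\rho\dif x-\rho u\dif t$. The map $(t,x)\mapsto(t,y)$ is bi-Lipschitz. By \cite{Wag}, the pair $(v,u)=(1/\rho,u)$ solves \eqref{eq:elasto} in the new variables, with $\sigma(v)=-P(1/v)$ and $\sigma'=\rho^2P'>0$. The production of $(\eta,q)$ is carried to that of $(\eta/\rho,\,q-u\eta)$. The transformed solution therefore has finite entropy, and Theorem \ref{thm:main} applies to it as above. The inverse change of variables maps Lipschitz curves to Lipschitz curves.
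\end{proof}

\end{document}
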